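\documentclass{amsproc}

\usepackage{amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Hilbert's 17th problem for copositive forms]
{On the degree of denominators in Hilbert's 17th problem
for copositive forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14P10; Secondary 11E25, 90C23}

\begin{abstract}
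We show that a non-negative even quartic form in $n$ variables is a sum
of squares of rational functions whose degrees are bounded by a
polynomial in $n$. The bound does not depend on the coefficients, and
the form may have zeros. More precisely, a quadratic form which is
non-negative on the positive orthant becomes a sum of products of
monomials and squares of linear forms after multiplication by a suitable
polynomial of degree $O(n^{11})$ with non-negative coefficients. A similar
statement holds on polyhedra. The proof uses a version of P\'olya's
theorem for families of polynomials, which is derived from Skoda's
division theorem.
\end{abstract}
\maketitle

\section*{Introduction}

By Artin's theorem \cite{Ar}, a non-negative real polynomial is a sum of
squares of rational functions. It is an old problem to determine how
large the degrees of these functions have to be. The general upper bound
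of Lombardi, Perrucci and Roy \cite{LPR} is a tower of five exponentials.
The lower bound of Blekherman, Gouveia and Pfeiffer \cite{BGP} for
quartics is linear in the number $n$ of variables (see also \cite{DS}).
This leaves open whether degrees polynomial in $n$ suffice. A much
studied test case is that of even quartic forms or, equivalently, of
copositive matrices. To recognise such a matrix is a co-NP-complete
problem \cite{MK}. For strictly positive forms one has P\'olya's
denominator \cite{Po}, \cite{PR}, but its degree cannot be bounded in
terms of $n$.

We prove a polynomial bound for all copositive forms, and for all
quadratic polynomials which are non-negative on a polyhedron. No such
bound seems to have been known. The denominator can be chosen with
non-negative coefficients, and only squares of linear forms are needed.
There are two steps. We show that, at each point of the orthant, suitable
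Schur complements of the form are positive with a margin which is
polynomial in $1/n$. We also show that inequalities of this kind can be
glued at a cost which depends neither on their number nor on the sizes of
their coefficients. We do not settle the question for arbitrary
non-negative polynomials.

\section{Basic definitions}\label{sec1}

We identify a real symmetric $n\times n$ matrix $Q$ with the quadratic
form $Q(x)=x^TQx$. The form is {\em copositive} if $Q(x)\ge0$ for all
$x\in\RR^n_{\ge0}$. An {\em even quartic} is a form
$F(y)=Q(y_1^2,\ldots,y_n^2)$. It is non-negative on $\RR^n$ if and only
if $Q$ is copositive. A {\em posynomial} is a non-zero polynomial with
non-negative coefficients.

Let $T$ be the set of finite sums of terms $x^ap(x)^2$, where $x^a$ is a
monomial and $p$ is a real polynomial. The leading forms of such terms are
non-negative on the orthant and therefore cannot cancel. Thus no term has
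greater degree than the sum.

\begin{definition}
A {\em multiplier} of a copositive form $Q$ is a non-zero element
$\sigma\in T$ with $\sigma Q\in T$.
\end{definition}

If $\sigma$ is a multiplier, then $s(y)=\sigma(y_1^2,\ldots,y_n^2)$ and
$sF$ are sums of squares of polynomials. Hence $F=s\cdot sF/s^2$ is a sum
of squares of rational functions with the denominator $s$. Conversely, let
$s\ne0$ and $sF$ be sums of squares. Averaging over the changes of signs
of the variables gives a multiplier of $Q$ of degree $\frac12\deg s$. So
the degree problem for even quartics is the problem of the least degree
of a multiplier.

\begin{example}
The Horn form $Q=(\sum x_i)^2-4\sum x_ix_{i+1}$, $i\in\ZZ/5$, is
copositive and does not belong to $T$. It has a linear multiplier
\cite{Pa}:
$$
\Bigl(\sum_i x_i\Bigr)Q=\sum_i x_i(x_i-x_{i+1}+x_{i+2}+x_{i+3}-x_{i+4})^2
+4\sum_i x_ix_{i+1}x_{i+3}.
$$
\end{example}

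In general the degree has to grow with $n$. The next statement adapts the
lower bound of \cite{BGP} to copositive forms. It is not used in the proof
of the upper bound.

\begin{proposition}\label{prop1}
For $n=4t+3$, $t\ge2$, there is a copositive form in $n$ variables all of
whose multipliers have degree at least $t-1$.
\end{proposition}

\begin{proof}
Let $m=2t+1$. In the variables $x_0$, $x_i$, $x_i'$ ($1\le i\le m$) put
$$
Q=\Bigl(\sum_{i=1}^m x_i-\frac m2x_0\Bigr)^2-\frac{x_0^2}8
+\sum_{i=1}^m x_ix_i'+M\sum_{i=1}^m(x_i+x_i'-x_0)^2 .
$$
On the cube given in the orthant by $x_0=1$, $x_i+x_i'=1$, this function
is affine in each $x_i$. At the vertex $v(b)=(1,b,\one-b)$,
$b\in\{0,1\}^m$, it equals $(|b|-m/2)^2-1/8>0$. Here $|b|=\sum b_i$, and
$\one$ is the vector with all coordinates equal to $1$. Thus $Q$ is
positive on the cube and, by compactness, copositive for large $M$.

For $c\in\RR$, define a linear functional on the functions on $\{0,1\}^m$
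by
$$
E_c\Bigl(\prod_{i\in I}b_i\Bigr)=\prod_{j=0}^{|I|-1}\frac{c-j}{m-j}.
$$
For $c=0,\ldots,m$ it is the average over the points with $|b|=c$. One has
$E_c(|b|g)=cE_c(g)$ if $\deg g<m$. By a theorem of Grigoriev \cite{Gr},
$E_c(g^2)\ge0$ if $\deg g\le t$ and $t<c<t+1$.

Suppose that $\sigma$ is a multiplier of degree at most $t-2$. Choose
$u\in\RR^n_{>0}$ with $\sigma(v(0)+u)\ne0$ and substitute
$x=v(b)+\delta u$, $\delta>0$. Each coordinate becomes a non-negative
combination of the idempotents $1$, $b_i$, $1-b_i$. Therefore $\sigma$ and
$\sigma Q$ become sums of squares of functions of degree at most $t$.
Let $\delta^kg(b)$ be the lowest non-zero term in the expansion of
$\sigma$ in $\delta$. For $t<c<t+1$, letting $\delta\to0$ gives
$$
E_c(g)\ge0,\qquad \bigl((c-m/2)^2-1/8\bigr)E_c(g)\ge0 .
$$
So $E_c(g)$, which is a polynomial in $c$, vanishes near $m/2$ and hence
identically. But $g$ is non-negative and non-zero, and thus $E_c(g)>0$ for
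some integer $c$. This is a contradiction.
\end{proof}

\begin{remark}
For $n\le4$ the constant $1$ is a multiplier of every copositive form
\cite{Di}. For $n=5$ there is always a linear multiplier \cite{DDGH}. The
usual hierarchies of approximations of the copositive cone (\cite{Pa},
\cite{PVZ}) use the multipliers $(\sum x_i)^r$. For $n=5$ one of them
always works \cite{SV}, but $r$ is unbounded \cite{DDGH}. For $n\ge6$
there are copositive forms for which none of them works \cite{LV}. For
$n\ge5$ the copositive cone is not a spectrahedral shadow \cite{BKT}, so
no single multiplier serves all forms.
\end{remark}

\section{On P\'olya's theorem for a family of polynomials}\label{sec2}

Let $h=\sum_{b\in B}h_bx^b$, $h_b>0$, be a posynomial in $n$ variables.
Let $P$ be its Newton polytope, i.e., the convex hull of $B$.

\begin{definition}
A polynomial $f$ is {\em dominated} by $h$ if $f=\sum_{b\in B}f_bx^b$ with
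$|f_b|\le h_b$ for all $b\in B$.
\end{definition}

It is convenient to pass to variables in which $P$ has full dimension.
Choose $b_0\in B$ and a basis $l_1,\ldots,l_m$ of the lattice generated by
$B-b_0$; here $m\le n$. The map $x\mapsto w=(x^{l_1},\ldots,x^{l_m})$ sends
$\RR^n_{>0}$ onto $\RR^m_{>0}$. After division by $x^{b_0}$, the polynomial
$h$ and all polynomials dominated by it become Laurent polynomials in $w$.
We call this the {\em reduced situation}. In it we keep the letters $h$,
$B$, $P$, so that $B\subset\ZZ^m$ and $\dim P=m$.

Consider the reduced situation with $m\ge1$. For a positive integer $N$ and
$a\in\ZZ^m$ put
$$
I_N(a)=\int_{\RR^m}e^{\langle a,t\rangle}h(e^t)^{-N}\,dt,
\qquad c_N(a)=1/I_N(a),
$$
where $e^t=(e^{t_1},\ldots,e^{t_m})$ and $1/\infty=0$. The ratio of
$h(e^t)$ to $\exp\max_{b\in B}\langle b,t\rangle$ lies between two positive
constants. Hence $c_N(a)>0$ exactly when $a$ is an interior point of $NP$.

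We need the division theorem of Skoda \cite[Th\'eor\`eme 1]{Sk}, which
says the following. Let $\Omega\subset\CC^m$ be a pseudoconvex open set,
$\psi$ a plurisubharmonic function on $\Omega$, and $g=(g_1,\ldots,g_p)$ a
system of holomorphic functions on $\Omega$. Let $q=\min(m,p-1)$ and
$\alpha>1$. If $\phi$ is holomorphic and
$$
J=\int_\Omega|\phi|^2|g|^{-2\alpha q-2}e^{-\psi}\,dV<\infty,
$$
then $\phi=\sum g_i\phi_i$ for some holomorphic functions $\phi_i$ with
$$
\sum_i\int_\Omega|\phi_i|^2|g|^{-2\alpha q}e^{-\psi}\,dV
\le\frac{\alpha}{\alpha-1}\,J .
$$

\begin{proposition}\label{prop2}
In the reduced situation, for $N>m\ge1$ and $a\in\ZZ^m$ one has
$$
\sum_{b\in B}h_b\,c_N(a-b)\ge\Bigl(1-\frac mN\Bigr)c_{N+1}(a).
$$
\end{proposition}

\begin{proof}
We may assume that $I_{N+1}(a)<\infty$. Take $\Omega=(\CC\setminus\{0\})^m$,
$\psi=\sum\log|z_i|^2$, $g_b=\sqrt{h_b}\,z^b$ for $b\in B$, and
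$\phi=z^a$. The set $B$ has at least $m+1$ elements, so $q=m$. Take
$\alpha=N/m$. In the coordinates $t_i=\log|z_i|^2$, $\vartheta_i=\arg z_i$
we have $|g|^2=h(e^t)$ and $e^{-\psi}dV=2^{-m}\,dt\,d\vartheta$.

Let $z^a=\sum g_b\phi_b$ be the decomposition given by Skoda's theorem, and
let $\gamma_b$ be the coefficient of $z^{a-b}$ in the Laurent series of
$\phi_b$. Comparison of coefficients and Parseval's identity on the tori
$t={\rm const}$ give
$$
\sum_b\sqrt{h_b}\,\gamma_b=1,\qquad
\sum_b|\gamma_b|^2I_N(a-b)\le\frac N{N-m}\,I_{N+1}(a).
$$
In particular $\gamma_b=0$ whenever $I_N(a-b)=\infty$; such terms are
omitted. By the Cauchy--Schwarz inequality,
$$
1\le\Bigl(\sum_b h_b\,c_N(a-b)\Bigr)\,\frac N{N-m}\,I_{N+1}(a).
$$
This is the required inequality.
\end{proof}

We return to an arbitrary posynomial $h$ in $n$ variables.

\begin{proposition}\label{prop3}
Let $\calF$ be a finite family of polynomials dominated by $h$, and let
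$0<\eps\le1$. Suppose that for each $x\in\RR^n_{>0}$ there is an
$f\in\calF$ with $f(x)\ge\eps h(x)$. Let $N\ge4n/\eps^2$ be an integer.
Then there are polynomials $G_f$, $f\in\calF$, not all zero, with
non-negative coefficients and with exponents in $NP$, such that
$\sum_{f}G_f\,f$ has non-negative coefficients.
\end{proposition}

\begin{proof}
If $h$ is a monomial, some $f$ is a positive multiple of $h$. We take
$G_f=h^N$ for this $f$ and zero for the others. Otherwise we pass to the
reduced situation. It suffices to find Laurent polynomials $G_f$ in $w$ with
the stated properties. Indeed, after multiplication by $x^{Nb_0}$ their
exponents lie in the original polytope $NP$, so they become polynomials in
$x$.

Choose a measurable partition $\RR^m=\bigsqcup_{f\in\calF}U_f$ such that
$f(e^t)\ge\eps h(e^t)$ on $U_f$. Put
$$
G_f=\sum_{a}\Bigl(c_N(a)^2\int_{U_f}e^{\langle a,t\rangle}
h(e^t)^{-N}\,dt\Bigr)w^a ,
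$$
where $a$ runs over the interior lattice points of $NP$. Such points exist
because $N\ge m+1$: one can take a sum of $N$ points of $B$ among which
$m+1$ are affinely independent. Hence $\sum_fG_f=\sum_ac_N(a)w^a\ne0$.

All exponents of $\sum_fG_f\,f$ are interior points of $(N+1)P$. Fix such a
lattice point $a$ and let $C_a$ be the coefficient of $w^a$. Define a
probability measure $\nu$ on $\RR^m$, functions $p_b$ and numbers $\pi_b$ by
\begin{gather*}
d\nu=c_{N+1}(a)\,e^{\langle a,t\rangle}h(e^t)^{-N-1}\,dt,\\
p_b(t)=\frac{h_be^{\langle b,t\rangle}}{h(e^t)},\qquad
\pi_b=\frac{h_b\,c_N(a-b)}{c_{N+1}(a)} .
\end{gather*}
Then $\sum_bp_b=1$ and
\begin{equation}\label{eq1}
e^{\langle a-b,t\rangle}h(e^t)^{-N}\,dt
=\frac{h_b}{c_{N+1}(a)}\,\frac{d\nu}{p_b}.
\end{equation}
Integrating (\ref{eq1}) we get $\int d\nu/p_b=1/\pi_b$ if $\pi_b>0$.
Therefore $\int(\pi_b^2/p_b)\,d\nu=\pi_b$ for all $b$. Expanding the
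squares, we obtain
$$
\int\sum_b\frac{(\pi_b-p_b)^2}{p_b}\,d\nu=1-\sum_b\pi_b,\qquad
\int\sum_b\frac{(\pi_b+p_b)^2}{p_b}\,d\nu=1+3\sum_b\pi_b .
$$
The first integral is at most $m/N$ by Proposition~\ref{prop2}. It is also
non-negative, so the second one is at most $4$. The Cauchy--Schwarz
inequality now gives
\begin{equation}\label{eq2}
\int\sum_b\Bigl|\frac{\pi_b^2}{p_b}-p_b\Bigr|\,d\nu
\le2\sqrt{\frac mN}\le\eps .
\end{equation}

For $t\in U_f$ put $\theta_b(t)=f_b/h_b$. Then $|\theta_b|\le1$, and
$\sum_b\theta_bp_b\ge\eps$ everywhere by the choice of the partition. From
the definition of $G_f$ and from (\ref{eq1}) and (\ref{eq2}) we conclude that
$$
\frac{C_a}{c_{N+1}(a)}=\int\sum_b\theta_b\,\frac{\pi_b^2}{p_b}\,d\nu
\ge\int\sum_b\theta_bp_b\,d\nu-\eps\ge0 .
$$
Thus all coefficients are non-negative.
\end{proof}

\begin{remark}
For $h=1+w_1+\ldots+w_m$ the polynomial $\sum_ac_N(a)w^a$ is a monomial
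times a power of $h$, i.e., P\'olya's multiplier. Handelman \cite{Ha}
extended P\'olya's theorem for one polynomial to arbitrary Newton
polytopes. In general $\sum_ac_N(a)w^a$ is a Bergman kernel. The use of such
kernels in positivity theorems goes back to \cite{Qu} and \cite{CD}; see
also \cite{Va}. Skoda's theorem was applied to degree bounds in the
Nullstellensatz by Brownawell \cite{Br}. What matters for us is that $N$
depends only on $n$ and $\eps$. In our application both $B$ and $\calF$ are
very large, and there is no control of the numbers $h_b$.
\end{remark}

\section{The multiplier of a copositive form}\label{sec3}

For $I,J\subset\{1,\ldots,n\}$, let $Q_{I,J}$ be the submatrix of $Q$ with
rows $I$ and columns $J$, and let $Q_I=Q_{I,I}$. We write $S+i$ and $S-k$
for $S\cup\{i\}$ and $S\setminus\{k\}$, and $x_S=\prod_{i\in S}x_i$. Let
$\calS_r$ be the family of all $r$-element sets $S$ for which $Q_S$ is
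positive definite. By convention $\calS_0=\{\emptyset\}$ and
$\det Q_\emptyset=1$. For $S\in\calS_r$, the {\em Schur complement} $Q/S$ is
the quadratic form obtained by minimising $Q$ over all real values of the
variables $x_k$, $k\in S$. The form $Q-Q/S$ is positive semidefinite, and
$$
\det Q_S\cdot(Q/S)_{ij}=\pm\det Q_{S+i,S+j}\qquad(i,j\notin S).
$$
We put
\begin{align*}
f_S&=\det Q_S\cdot x_S^2\cdot(Q/S)(x),\\
h_r&=\sum_{S\in\calS_r}\ \sum_{i,j\notin S}
|\det Q_{S+i,S+j}|\;x_S^2\,x_ix_j .
\end{align*}
For every subfamily $\calT\subset\calS_r$, the polynomial
$\sum_{S\in\calT}f_S$ is dominated by $h_r$.

\begin{theorem}\label{theo1}
Let $Q$ be a copositive form in $n$ variables. There are a homogeneous
posynomial $G$ of degree at most $4\cdot10^6\,n^{11}$ and positive
semidefinite quadratic forms $Q_a$ such that
\begin{equation}\label{eq3}
G(x)\,Q(x)=\sum_{|a|=\deg G}x^a\,Q_a(x).
\end{equation}
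In particular $G$ is a multiplier of $Q$.
\end{theorem}

\begin{corollary}
Every non-negative even quartic in $n$ variables is a sum of squares of
rational functions with a common denominator of degree at most
$8\cdot10^6\,n^{11}$. The denominator can be chosen to be a sum of squares
of monomials.
\end{corollary}

\begin{proof}
The corollary is obtained from the theorem by the substitution $x_i=y_i^2$,
as in Section~\ref{sec1}.

If $Q$ is positive semidefinite, we take $G=1$. Suppose that it is not. Let
$R\le n-1$ be the greatest $r$ with $\calS_r\ne\emptyset$. No Schur
complement $Q/S$ is zero, so $h_0,\ldots,h_R$ are posynomials. Their
product $h$ is homogeneous of degree
$$
e=\sum_{r=0}^R(2r+2)\le n(n+1).
$$
Let $\calF$ be the family of the polynomials
$$
f=\frac h{h_r}\sum_{S\in\calT}f_S,\qquad
0\le r\le R,\quad\emptyset\ne\calT\subset\calS_r .
$$
All of them are dominated by $h$. Each can be written as $f=g_fQ-E_f$, where
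$$
g_f=\frac h{h_r}\sum_{S\in\calT}\det Q_S\cdot x_S^2,\qquad
E_f=\frac h{h_r}\sum_{S\in\calT}\det Q_S\cdot x_S^2\cdot(Q-Q/S).
$$
Here $g_f$ is a homogeneous posynomial of degree $e-2$, and $E_f$ is a sum
of products of monomials and positive semidefinite quadratic forms.

Suppose that $\calF$ satisfies the hypothesis of Proposition~\ref{prop3}
with $\eps=1/(640n^4)$. Take $N=4n/\eps^2=1638400\,n^9$. We get polynomials
$G_f$, homogeneous of degree $Ne$, such that $H=\sum_fG_f\,f$ has
non-negative coefficients. Then $G=\sum_fG_f\,g_f$ is a homogeneous
posynomial of degree $(N+1)e-2\le4\cdot10^6\,n^{11}$, and
$$
GQ=H+\sum_fG_fE_f .
$$
Every monomial of $H$ has degree greater than $n$ and is therefore divisible
by some $x_i^2$. So the right-hand side has the form required in
(\ref{eq3}). It remains to check the hypothesis, and this is the content of
the next theorem.
\end{proof}

\begin{theorem}\label{theo2}
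Let $Q$ be copositive and not positive semidefinite. For each
$x\in\RR^n_{>0}$ there are an $r$ and a non-empty subfamily
$\calT\subset\calS_r$ such that
$$
\sum_{S\in\calT}f_S(x)\ge\frac{h_r(x)}{640\,n^4}.
$$
\end{theorem}

\begin{proof}
Replace $Q$ by the matrix $(x_iQ_{ij}x_j)$. This preserves the assumptions
and the families $\calS_r$, and the old values of $f_S$ and $h_r$ at $x$ are
the new values at $\one$. So we may assume that $x=\one$. Let $-\lambda<0$
be the least eigenvalue of $Q$. Put
$$
\Delta_S=\det Q_S,\qquad q_S=(Q/S)(\one),\qquad
P_j=\sum_{S\in\calS_j}\Delta_S,\qquad\tau=36n^2\lambda .
$$
Thus $f_S(\one)=\Delta_Sq_S$, $P_0=1$ and $P_n=0$. Let $r\ge0$ be the least
index with $P_{r+1}<\tau P_r$. Then $P_r>0$ and
\begin{equation}\label{eq4}
P_{j-1}\le P_j/\tau\qquad\mbox{for}\ 1\le j\le r .
\end{equation}
The family $\calT$ will be found in $\calS_r$ or in $\calS_{r-1}$.

We first estimate $h_j(\one)$ for $j\le r$. Let $A=Q+2\lambda\,{\rm Id}$.
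This matrix is positive definite, and $A\pm Q$ are positive semidefinite.
Hence $Q=A^{1/2}CA^{1/2}$, where $C$ has operator norm at most $1$. Passing
to exterior powers, for $|I|=|J|$ we get
$$
|\det Q_{I,J}|\le(\det A_I\,\det A_J)^{1/2}\le\tfrac12(\det A_I+\det A_J).
$$
It follows that
$$
h_j(\one)\le n\sum_{S\in\calS_j}\sum_{i\notin S}\det A_{S+i}.
$$
For $I=S+i$ one has
$\det A_I=\sum_{K\subset I}(2\lambda)^{|I|-|K|}\Delta_K$. The matrix
$Q_{K\setminus\{i\}}$ is positive definite. So either $\Delta_K\le0$ or $Q_K$
is positive definite, and we may drop the terms of the first kind. Each set
$I$ comes from at most $n$ pairs $(S,i)$. A set $K$ with $j+1-l$ elements lies
in at most $n^l$ sets $I$. Using (\ref{eq4}) and $2n\lambda/\tau\le1/2$, we
obtain
$$
h_j(\one)\le n^2\sum_{l=0}^{j+1}(2n\lambda)^lP_{j+1-l}
\le n^2\,(P_{j+1}+4n\lambda P_j).
$$
In particular,
\begin{equation}\label{eq5}
h_r(\one)\le40n^4\lambda P_r,\qquad\mbox{and}\qquad
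h_{r-1}(\one)\le2n^2P_r\quad\mbox{if}\ r\ge1 .
\end{equation}

Call a set $S\in\calS_r$ {\em good} if $\Delta_S\ge18n\lambda\,\Delta_{S-k}$
for all $k\in S$. For $r=0$ the empty set is good. For $r\ge1$, each element
of $\calS_{r-1}$ lies in at most $n$ elements of $\calS_r$. Hence the sum of
$\Delta_S$ over the sets which are not good is at most
$18n^2\lambda P_{r-1}\le P_r/2$. In both cases
\begin{equation}\label{eq6}
\sum_{S\ {\rm good}}\Delta_S\ge P_r/2 .
\end{equation}

Let $S$ be good. Let $y\in\RR^n$ be the point at which $Q$ is minimal subject
to $y_i=1$ for $i\notin S$. Then $Q(y)=q_S$, and $(Qy)_k=0$ for $k\in S$. The
vector $u=\one-y$ is supported in $S$. We distinguish two types of good sets.

{\em The first type:} $|u_k|\le1/2$ for all $k$. Let $\xi$ be a unit
eigenvector of $Q$ with the eigenvalue $-\lambda$. Both points $y\pm\xi/2$
lie in $\RR^n_{\ge0}$. Since $Q$ is copositive,
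$$
0\le Q(y+\xi/2)+Q(y-\xi/2)=2q_S-\lambda/2 .
$$
Therefore
\begin{equation}\label{eq7}
f_S(\one)\ge\lambda\Delta_S/4 .
\end{equation}

{\em The second type:} $\max_k|u_k|>1/2$. This can occur only for $r\ge1$.
Choose an index $k=k(S)\in S$ at which the maximum is attained. For a vector
$v$ supported in $S$ one has $Q(y+v)=q_S+Q(v)$. The number $q_{S-k}$ is the
minimum of this expression subject to $v_k=u_k$. Hence
$$
q_{S-k}=q_S+\frac{u_k^2}{(Q_S^{-1})_{kk}}
=q_S+u_k^2\,\frac{\Delta_S}{\Delta_{S-k}} .
$$
All coordinates of $y$ have absolute value at most $1+|u_k|\le3|u_k|$, so
$q_S\ge-\lambda|y|^2\ge-9n\lambda u_k^2$. Since $S$ is good,
\begin{equation}\label{eq8}
f_{S-k}(\one)\ge u_k^2\,(\Delta_S-9n\lambda\Delta_{S-k})\ge\Delta_S/8 .
\end{equation}

By (\ref{eq6}), the sum of $\Delta_S$ over the good sets of one of the two
types is at least $P_r/4$. If this holds for the first type, let $\calT$
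consist of these sets. By (\ref{eq7}) and (\ref{eq5}),
$$
\sum_{S\in\calT}f_S(\one)\ge\frac{\lambda P_r}{16}
\ge\frac{h_r(\one)}{640n^4}.
$$
If it holds for the second type, let $\calT\subset\calS_{r-1}$ consist of the
sets $S-k(S)$. Each of them comes from at most $n$ sets $S$. By (\ref{eq8})
and (\ref{eq5}),
$$
\sum_{S'\in\calT}f_{S'}(\one)\ge\frac{P_r}{32n}
\ge\frac{h_{r-1}(\one)}{64n^3}.
$$
This proves Theorem~\ref{theo2}, and with it Theorem~\ref{theo1}.
\end{proof}

The bound in Theorem~\ref{theo1} is uniform in the coefficients. So one can
pass to limits and replace the orthant by any polyhedral cone.

\begin{theorem}\label{theo3}
Let $L=(L_1,\ldots,L_m)$ be linear forms on $\RR^n$ which are all positive at
some point. Let $q$ be a quadratic form which is non-negative on the cone
$C=\{L_1\ge0,\ldots,L_m\ge0\}$. Then
$$
G(L)\,q=\sum_{|a|=\deg G}L^a\,q_a
$$
for a homogeneous posynomial $G$ in $m$ variables of degree at most
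$4\cdot10^6\,m^{11}$ and positive semidefinite quadratic forms $q_a$ on
$\RR^n$.
\end{theorem}

\begin{proof}
Let $W=\ker L$. For $x\in C$ the form $q$ is bounded from below on $x+W$.
Hence $q|_W$ is positive semidefinite and its kernel is $q$-orthogonal to
$C$, and thus to $\RR^n$. So $q'(x)=\min_{w\in W}q(x+w)$ is a quadratic form
on $\RR^n/W$. It is non-negative on $C$, and $q-q'$ is positive semidefinite.
It suffices to treat $q'$. Therefore we may assume that $W=0$ and identify
$\RR^n$ with the subspace $V=L(\RR^n)$ of $\RR^m$.

Extend $q$ to a quadratic form on $\RR^m$. For $\delta>0$ and large $M$, the
form
$$
q(y)+\delta|y|^2+M\,{\rm dist}(y,V)^2
$$
is copositive, by compactness of the standard simplex. Apply
Theorem~\ref{theo1} to it and restrict (\ref{eq3}) to $V$. This gives the
required identity for $q+\delta|L|^2$. Normalise it so that the sum of the
coefficients of $G$ is $1$. Let $\delta\to0$ along a sequence on which
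$\deg G$ is constant. On a small closed ball on which all $L_i$ are positive,
the left-hand sides are uniformly bounded and all terms on the right are
non-negative. Hence the forms $q_a$ stay bounded. A convergent subsequence
gives the identity for $q$.
\end{proof}

A polynomial of degree $2$ which is non-negative on a full-dimensional
polyhedron with $m$ facets is reduced to Theorem~\ref{theo3} by
homogenisation, with $m+1$ in place of $m$.

\begin{remark}
By Proposition~\ref{prop1} and Theorem~\ref{theo1}, the degree needed for
copositive forms grows at least like $n$ and at most like $n^{11}$. We have not
tried to optimise the exponent. Proposition~\ref{prop3} holds for polynomials
of any degree. The restriction to quadratic forms comes from
Theorem~\ref{theo2}: there we use that minimising over some of the variables
gives a polynomial again. For this reason the argument does not apply to
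arbitrary non-negative quartics.
\end{remark}

\begin{remark}
Schur complements with respect to positive definite principal submatrices are
a classical tool in tests for copositivity; see \cite{Vl}. Such tests may
involve exponentially many cases, and Proposition~\ref{prop3} allows us to
combine all of them at once. Weighting subsets by principal minors, as in the
proof of Theorem~\ref{theo2}, is known in matrix approximation as volume
sampling \cite{DRVW}.
\end{remark}

\end{document}
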